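# Packing a Simple Polygon with Unit Squares is NEXP-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is NEXP-complete to decide whether $k$ axis-aligned unit squares can be packed into a simple polygon $P$, where $k$ and the rational coordinates of $P$ are written in binary. This holds even when the number of vertices of $P$ is bounded by an absolute constant. Consequently, the problem is not in NP and has no polynomial-time algorithm, and these statements need no complexity assumption. The best previous lower bound was NP-hardness [Abrahamsen and Stade, FOCS 2024], and for grid polygons the problem is known to be in NP [El-Khechen, Dulieu, Iacono and van Omme, CCCG 2009].

Our polygon is a tiny perturbation of a polygon that has room for the grid packing and nothing better. The displacements of the squares travel along rows and columns and are reflected by diagonal edges, so one edge can steer exponentially many signals. We wind the signals into a spiral and let a fixed program act on all of them at once.

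## 1 Introduction

Few packing problems are easier to state than that of fitting identical boxes onto a floor of a given shape. We study the following version, which we call Square-Packing. The input is a polygon $P$ with rational vertices and an integer $k$, all in binary. The question is whether $P$ contains $k$ axis-aligned unit squares with disjoint interiors. Its complexity for simple polygons is Problem 56 of The Open Problems Project [8].

For polygons with holes, NP-hardness dates from 1981 [6, 10]. Baur and Fekete [5] conjectured that simple grid polygons admit a polynomial-time algorithm. Abrahamsen and Stade [4] refuted this, unless P = NP, by proving NP-hardness for orthogonally convex polygons with half-integer coordinates.

Upper bounds are delicate, because $k$ can be exponential in the input size and a list of positions is then too long to be a certificate. El-Khechen, Dulieu, Iacono and van Omme [9] overcame this for orthogonal polygons with half-integer coordinates, where they proved membership in NP. One might expect the same for general polygons, since a polygon with few edges seems unable to force a complicated packing. We show that the opposite is true.

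**Theorem 1.** *Square-Packing is NEXP-complete. There is a constant $c$ such that it is NEXP-hard even for simple polygons with at most $c$ vertices.*

The nondeterministic time hierarchy theorem [16] gives an unconditional consequence.

**Corollary 2.** *Square-Packing is not in NP. Moreover, for some $\epsilon>0$, no deterministic or nondeterministic algorithm solves it in time $O(2^{s^\epsilon})$ on inputs of $s$ bits. Both statements hold for simple polygons with at most $c$ vertices.*

Our polygons have slanted edges and hold exponentially many squares. Both features are unavoidable: by [9] the theorem fails for grid polygons, and for $k$ in unary the problem is in NP. We make no attempt to optimize $c$.

### 1.1 Other related work on packing

Hochbaum and Maass [12] gave an approximation scheme for packing squares. Aamand, Abrahamsen, Ahle and Rasmussen [1] showed that dominoes can be packed optimally into a grid polygon in polynomial time, even with binary coordinates. Packing a list of different convex pieces with rotations is $\exists\mathbb R$-complete [3], and reconfiguring unit squares in a simple polygon is PSPACE-hard [2].

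Hardness for exponential time is familiar from periodically specified problems [14] and from tilings. Gottesman and Irani [11] found a fixed set of tiles with matching rules for which tiling a square of given side length is NEXP-complete. This is the only hardness result that we use. Chen and Xie [7] recently proved that counting the tilings of a square by a fixed set of polyominoes is #EXP-complete. In these tiling problems the logic is built into the pieces, whereas our only piece is a plain square.

### 1.2 Technical overview

Section 2 reduces the geometry to a system of inequalities. We take a polygon with axis-parallel and diagonal edges whose only optimal packing is the grid packing, and move its edges very slightly. An optimal packing is then described by a small displacement of each square. Horizontal displacements are passed along rows and vertical ones along columns, and a diagonal edge links each row to a column. The use of crossing rows and columns as independent wires comes from [4].

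Section 3 introduces a problem called Conveyor. There are masses on a tape, and a typical instruction says that exactly $\kappa$ sites must each pass an amount $\delta$ to their right neighbor. The question is whether some initial state is turned into a translate of itself. A translation by one row of a tiling makes this a two-dimensional condition, and we show that a program of constant length can check the tiling.

Section 4 builds the polygon, with one corridor for each instruction. A mass is the difference between the displacements of two adjacent rows. A bump in the floor of a corridor pushes a column upwards, and a bump in the ceiling limits how often this push can step sideways on its way up. This counts the sites that act, in the spirit of the tester columns of [4]. The geometry yields only inequalities, but their sum is an equation, so all of them are tight.

## 2 Perturbed grid packings

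### 2.1 Frames and displacement systems

The *cell* $(i,j)$ is the square $[i,i+1]\times[j,j+1]$. A *frame* is a simple polygon $P_0$ with integer vertices and the following properties.

- Every edge is axis-parallel (a *wall*) or has slope $\pm1$ (a *mirror*).
- Each mirror meets two walls at interior angles of $135^\circ$, and distinct mirrors have $L_\infty$-distance at least $2$.
- For each lattice point $q$ on a mirror, the cell with corner $q$ on the inner side of the mirror is contained in $P_0$.

Let $D$ be the set of cells contained in $P_0$, and let $k=|D|$. The rest of $P_0$ consists of half-cell triangles along the mirrors. A cell of $D$ *rests on* an edge $e$ at a lattice point $q\in e$ if $q$ is a corner of the cell and either $e$ is a mirror or $e$ contains a side of the cell. Let $\nu_e$ be the outer normal of $e$ with entries in $\{0,\pm1\}$.

A *contact* is a pair $(e,q)$ as above, together with an integer $\beta(e,q)$. We require that no reflex vertex is a contact of both its edges. A set of contacts defines a *displacement system* with real unknowns $u_{i,j},v_{i,j}$ for $(i,j)\in D$. Its constraints are the following, whenever the cells involved belong to $D$.

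- **(D1)** $u_{i,j}\le u_{i+1,j}$ and $v_{i,j}\le v_{i,j+1}$.
- **(D2)** $u_{i,j}\le u_{i+1,j+1}$ or $v_{i,j}\le v_{i+1,j+1}$.
- **(D3)** $u_{i,j+1}\le u_{i+1,j}$ or $v_{i+1,j}\le v_{i,j+1}$.
- **(D4)** $\nu_e\cdot(u_{i,j},v_{i,j})\le\beta(e,q)$ if $(e,q)$ is a contact and $(i,j)$ rests on $e$ at $q$.

For small $\varepsilon>0$, conditions (D1)–(D3) say exactly that the cells do not overlap when each is translated by $\varepsilon(u_{i,j},v_{i,j})$.

### 2.2 Rigidity

We use a form of the standard half-integrality of inequalities in two variables; compare [13].

**Lemma 3.** *Given reals $x_1,\dots,x_r$ and $0<\eta\le 1/(20r)$, there are $\hat x_1,\dots,\hat x_r\in\frac12\mathbb Z$ with the following properties.*

1. *If an inequality $\pm x_i\pm x_j\le d$ or $\pm x_i\le d$ with $d\in\mathbb Z$ holds up to an error $\eta$, then the $\hat x_i$ satisfy it exactly.*
2. *If $\hat x_i$ is an integer, then $|\hat x_i-x_i|\le5r\eta$.*

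*Proof.* Choose $\theta\in(\eta,5r\eta]$ that differs by more than $\eta$ from every $\operatorname{dist}(x_i,\mathbb Z)$. This is possible because the excluded values have measure at most $2r\eta$. Put
$$\hat x=\tfrac12\big(\lfloor x+\theta\rfloor-\lfloor -x+\theta\rfloor\big).$$
This map is odd, and $\hat x_i$ is an integer only if it is within $\theta$ of $x_i$.

Let $y,y'\in\{0,\pm x_1,\dots,\pm x_r\}$ satisfy $y+y'\le d+\eta$. Then $\lfloor y+\theta\rfloor=\lfloor y+\theta-\eta\rfloor\le d+\lfloor-y'+\theta\rfloor$. Adding the same inequality with $y$ and $y'$ exchanged gives $\hat y+\hat y'\le d$. ∎

The next proof counts wasted area along the boundary, much as in Oler's inequality [15].

**Lemma 4.** *There is a constant $C$ such that the following holds for $0<\eta\le1/(Ck)$. If $k$ non-overlapping unit squares lie within distance $\eta$ of $P_0$, then they are the cells of $D$, each translated by at most $Ck\eta$.*

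*Proof.* Suppose first that the squares lie in $P_0$ and have half-integer corners. Divide each cell into four *quarters*. The frame contains $4k$ quarters in the cells of $D$ and one in each triangle.

Consider a mirror with $j$ triangles. Each of its $2j+1$ half-integer points is a corner of a quarter on the inner side, and that quarter can only be covered by the square with a corner at this point. The squares for consecutive points overlap. Hence at least $j$ of these quarters are uncovered, and exactly $j$ only if they are the quarters in the triangles.

Since $4k$ quarters are covered, equality holds at every mirror, and the squares tile the union of $D$. The leftmost of the lowest cells must be one of the squares. By induction, so is every cell.

In general, describe each square by its lower left corner $(x,y)$. The complement of $P_0$ is a union of half-cell triangles. A square avoids the interior of such a triangle exactly when one of several inequalities $\pm x\le d$, $\pm y\le d$, $\pm x\pm y\le d$ with integer right-hand sides holds. Our squares avoid each triangle once it is shrunk by $O(\eta)$, so they satisfy one of these inequalities up to an error $O(\eta)$. Non-overlap of two squares is also a disjunction of inequalities covered by Lemma 3.

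Rounding therefore gives a half-integer packing in $P_0$, which must be $D$. All rounded coordinates are integers, so they moved by $O(k\eta)$. ∎

### 2.3 Perturbing the boundary

A *stretch* is a sequence of contacts at consecutive lattice points of an edge, along which $\beta$ is affine.

**Lemma 5.** *Suppose we are given a frame with at most $s$ vertices, contacts forming at most $s$ stretches, and a positive integer $B\ge\max|\beta|$. In polynomial time we can compute a simple polygon $P$ with $O(s)$ rational vertices such that:*

1. *if the displacement system has a solution with all values in $[-B,B]$, then $k$ unit squares can be packed into $P$;*
2. *if $k$ unit squares can be packed into $P$, then the system has a solution.*

*Proof.* Put $\beta(e,q)=3B$ at the lattice points of $e$ that are not contacts. Interpolate linearly along $e$, and extend constantly beyond its ends. For a sufficiently large constant $C_1$, let $\zeta=1/(C_1k)$ and $\varepsilon=\zeta/(C_1kB^2)$. Replace the line of $e$ by the polygonal curve
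$$q\longmapsto q+\varepsilon\,\big(\beta(e,q)+\zeta\big)\,\nu_e/|\nu_e|^2 .$$
Its distance from the line and its slope relative to the line are $O(\varepsilon B)$. Consecutive curves thus cross exactly once near their common vertex, and the portions between crossings bound a simple polygon $P$. Locally, $P$ is the intersection of the inner sides of the two curves at a convex vertex, and their union at a reflex vertex.

Suppose a cell rests on $e$ at $q$ and is translated by $\varepsilon(u,v)$, where $|u|,|v|=O(kB)$. Its corner $q$ moves by $O(\varepsilon kB)$, and over this distance $\beta$ changes by $O(\varepsilon kB^2)\le\zeta$. Hence the corner is on the inner side of the curve if $\nu_e\cdot(u,v)\le\beta(e,q)$, and only if $\nu_e\cdot(u,v)\le\beta(e,q)+2\zeta$.

A solution bounded by $B$ satisfies the first of these inequalities at all lattice points, whether they are contacts or not. By linear interpolation, each translated cell is on the inner side of the curves of the edges on which it rests. A cell may also touch a reflex vertex without resting on either edge. It is then on the inner side of a curve for which this vertex is not a contact. So the translated cells form a packing in $P$.

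Conversely, $P$ lies within $O(\varepsilon B)$ of $P_0$. By Lemma 4, a packing of $k$ squares consists of the cells of $D$ translated by vectors $\varepsilon(u,v)$ with $|u|,|v|=O(kB)$. These satisfy (D1)–(D3), and they satisfy (D4) up to an error $2\zeta$. (If $q$ is a reflex vertex, use a point of the cell's side at distance $O(\varepsilon kB)$ from the corner instead of the corner itself.) Lemma 3 gives an exact solution. ∎

## 3 The problem Conveyor

A *state* is a finitely supported function $g:\mathbb Z\to\mathbb R_{\ge0}$. We call $g(x)$ the *mass* at the *site* $x$. There are two kinds of steps.

- A *pour* adds a given integer, possibly negative or zero, to every site of a given interval. The result must be a state.
- A *move* has a given *amount* $\delta$ and *count* $\kappa$. It turns $r+\delta\mathbf 1_S$ into $r+\delta\mathbf 1_{S+1}$, for any state $r$ and any set $S$ of exactly $\kappa$ *selected* sites.

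A *program* consists of steps $1,\dots,L$ and positive integers $\gamma_0,\dots,\gamma_L$, called *caps*. If step $\ell$ is a move, we require that its amount equals $\gamma_{\ell-1}$ or $\gamma_\ell$. A *run* is a sequence of states $g_0,\dots,g_L$ that follows the steps and satisfies $g_\ell\le\gamma_\ell$. Caps that we do not specify are taken too large to matter.

The problem Conveyor is as follows.

**Input:** A program, an interval $I$ of at least three sites, and integers $W,m\ge0$, all in binary.

**Question:** Is there a *closed* run, meaning one in which $g_0$ is supported in $I$, has total mass $m$, and satisfies $g_L(x)=g_0(x+W)$ for all $x$?

This section proves the following.

**Theorem 6.** *Conveyor is NEXP-hard, even when the number of steps is bounded by a constant.*

### 3.1 Tilings as sequences

Gottesman and Irani [11] prove the following. There are a fixed finite set of tiles, fixed horizontal and vertical matching rules, and a fixed corner tile, for which this problem is NEXP-complete: given $w$ in binary, can the $w\times w$ grid be tiled according to the rules, with the corner tile in all four corners? We may assume that $w$ exceeds any constant. We write such a tiling row by row.

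**Lemma 7.** *There are a finite set $\Sigma$ of labels, two labels $\alpha,\omega$, and relations $R_h,R_v\subseteq\Sigma^2$, both containing $(\alpha,\alpha)$ and $(\omega,\omega)$, with the following property for $w\ge2$. The $w\times w$ grid can be tiled if and only if some $\sigma:\mathbb Z\to\Sigma$ satisfies*
$$\sigma_i=\alpha\ \ (i\le0),\qquad \sigma_i=\omega\ \ (i>w^2),\qquad(\sigma_i,\sigma_{i+1})\in R_h,\quad(\sigma_i,\sigma_{i+w})\in R_v\ \ (i\in\mathbb Z).$$

*Proof.* Besides $\alpha$ and $\omega$ there are *proper* labels. Each consists of a tile and six flags: top, bottom, left, right, diag and next. A label that has top or bottom, and also left or right, must carry the corner tile. In addition to $(\alpha,\alpha)$ and $(\omega,\omega)$, we allow the following pairs, where $\tau,\tau'$ are proper.

| Pair | in $R_h$ if | in $R_v$ if |
|---|---|---|
| $(\alpha,\tau')$ | $\tau'$ has left and diag, but not next | $\tau'$ has top |
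| $(\tau,\omega)$ | $\tau$ has right and diag | $\tau$ has bottom |
| $(\tau,\tau')$ | right$(\tau)$ = left$(\tau')$; diag$(\tau)$ = next$(\tau')$; if $\tau'$ has top, it has neither left nor diag; the tiles match horizontally unless $\tau$ has right | $\tau$ lacks bottom; $\tau'$ lacks top; they agree on left and right; next$(\tau)$ = diag$(\tau')$; the tiles match vertically |

A tiling gives a valid sequence, where diag marks the main diagonal and next marks the positions following it.

Conversely, the proper labels of a valid sequence fill an interval $[s,e]\subseteq[1,w^2]$. Its length is at least $w$, because $(\alpha,\omega)\notin R_v$. Top marks its first $w$ positions and bottom its last $w$. By induction, left holds at $i$ exactly when $i\equiv s\pmod w$, and diag exactly when $i\equiv s\pmod{w+1}$.

Position $e$ has diag, so $e-w\ge s$. It also has right, so $e-w$ has right and $e-w+1$ has left. Thus $e-s\equiv w^2-1\pmod{w(w+1)}$, which forces $[s,e]=[1,w^2]$. The tiles form a valid tiling. ∎

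### 3.2 Creating periodic patterns

A pour is uniform, so we need a way to create exponentially many separate objects. For a pattern $\pi=(\pi_1,\dots,\pi_p)$ and an interval $J$ of length $\kappa p$, let $\pi^J$ repeat $\pi$ along $J$ and vanish elsewhere.

**Lemma 8.** *Let $\pi$ consist of nonnegative integers with sum divisible by $p$ and a unique largest entry $H$.*

1. *If $\pi_p=H$, there is a program with $O(p)$ steps and the following property. For each state $g\le H$ that vanishes on $J\cup(J-p)$, some run starts in $g$, and every such run ends in $g+\pi^J$.*
2. *If $\pi_1=H$, there is a program with $O(p)$ steps and the following property. For each state $g\le H$ that vanishes on $J\cup(J+p)$, some run ends in $g$, and every such run starts in $g+\pi^J$.*

*Proof.* Reversing time and reflecting the tape turns moves into moves, so it suffices to prove the first claim. Put $\mu_0=H+1$ and $\mu=\mu_0+\frac1p\sum_x\pi_x$. All moves below have count $\kappa$.

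1. Pour $\mu$ on $J-p$.
2. For $x=1,\dots,p$, move the amount $x\mu$, with cap $x\mu$ before the move.
3. For $x=1,\dots,p-1$, move the amount $\delta_x=\sum_{y>x}(\mu_0+\pi_y)$, with cap $\delta_x$ after the move.
4. Pour $-\mu_0$ on $J$.

In the intended run, one heap travels through each period of $J-p$ and collects its mass. It then travels through the next period and leaves $\mu_0+\pi_x$ on the $x$th site. All caps are respected.

Now consider any run. The mass of $g$ is too small ever to be selected. Just before the move of amount $p\mu$, all the poured mass must sit on $\kappa$ sites, with $p\mu$ on each. No mass has traveled farther than $p-1$, so each of these sites has collected exactly the $p$ sites ending with itself. They are therefore the last sites of the periods. From then on, only the $\kappa$ heaps are large enough to be selected. ∎

### 3.3 Tokens and marks

Identify $\Sigma$ with $\{0,\dots,Q-1\}$, and let
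$$\Lambda=12Q^2,\qquad p=144\Lambda,\qquad K=w^2+w+5.$$
We assume $K\ge16Q^2$. We shift the indices in Lemma 7, so that now $\sigma_i=\alpha$ is required for $i\le w+5$ and $\sigma_i=\omega$ for $i>K$.

**Codes and probes.** The *code* of a label $\sigma$ is $4\sigma$. The *probes* for a label $\tau$ are the numbers $4Q\tau+\varphi$ with $\varphi\in\{0,2,8Q^2\}$. All of these are even and lie in $[0,\Lambda]$. The difference between a probe for $\tau$ and the code of $\sigma$ determines both labels: its residue modulo $4$ and its size reveal $\varphi$, and $Q\tau-\sigma$ reveals $\sigma$ and $\tau$.

Let $E$ be the set of even integers in $[-5\Lambda,5\Lambda]$. For a relation $R\subseteq\Sigma^2$, define the nonempty set of forbidden differences
$$F(R)=E\setminus\{\lambda-4\sigma:(\sigma,\tau)\in R,\ \lambda\text{ is a probe for }\tau\}.$$

**Blocks.** *Block* $c$ consists of the sites in $[cp,(c+1)p)$. It is divided into *zones* $0,\dots,5$ of length $24\Lambda$. Its *home* is the even site $cp+12\Lambda$. For $j\ge1$, the *center* of zone $j$ is the odd site $cp+24\Lambda j+12\Lambda+1$.

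A *mark* is one unit of mass. The *rails* of a block are marks at the following offsets from the centers: in zone 1, all elements of $E$ that are not codes, and in zone 2, all elements of $E$ that are not probes. Let $\rho$ be the number of these marks. Choose $H>(2K+6)p$, with $H=O(K)$, such that $p$ divides $H+\rho$. A block is *regular with label $\sigma$* if it holds the rails, a mass $H$ at offset $4\sigma$ from its home, and nothing else.

**Instructions.** The masses $H$ will be $K$ *tokens* that follow a common schedule. The schedule gives each token a *nominal position*, initially the home of its block, and gives all tokens a common mass $h$, initially $H$. The *lag* of a token is its actual position minus its nominal position. There are two kinds of instructions.

An *advance* increases the nominal position by $2$. It consists of two moves of count $K$. The first has amount $h$ and is preceded by the cap $h$. The second has amount $h'$ and is followed by the cap $h'$, which becomes the new token mass. There are four variants, described by their effect on the site that a token passes through.

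| Variant | $h'$ | Cap between the moves | Effect on the site |
|---|---|---|---|
| pass | $h$ | $h+1$ | none |
| write | $h-1$ | $h+1$ | adds a mark |
| erase | $h+1$ | $h+1$ | removes a mark |
| test | $h$ | $h$ | the site must be empty |

A *guess with total $\Delta$*, where $|\Delta|\le\Lambda K$, increases the nominal position by $\Lambda$. It consists of $2\Lambda$ moves of amount $h$, with all caps equal to $h$. Their counts are nonincreasing, differ by at most one, and sum to $\Lambda K+\Delta$.

A guess changes each lag by at most $\Lambda$. If the tokens are far apart and their paths are empty, any such changes with sum $\Delta$ can be realized. To see this, list the first token as many times as it must step, then the second, and so on, and deal this list cyclically to the $2\Lambda$ moves.

### 3.4 The program

A *sweep* takes the nominal position from one home to the next. It consists of an optional guess followed by advances. To *write* or *erase* a set $F$ in a zone, we use that variant for the advances whose nominal middle site has an offset in $F$ from the center. To *test* a zone, we use a test at its center. All other advances are passes.

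Let $\Delta_0=4\omega-4\alpha$ and $T=4Q^2K$. The core of the program is the following six sweeps.

| Sweep | Total of the guess | Action |
|---|---|---|
| 1 | no guess | write $F(R_v)$ in zone 3 |
| 2 | $(w+1)\Delta_0$ | test zone 1; write $F(=)$ in zone 4 and $F(R_h^{-1})$ in zone 5 |
| 3 | $T$ | test zones 2, 3 and 4 |
| 4 | no guess | test zone 5 |
| 5 | $(3-w)\Delta_0-T$ | erase $F(R_v)$ in zone 3 |
| 6 | $(w+1)\Delta_0$ | erase $F(=)$ in zone 4 and $F(R_h^{-1})$ in zone 5 |

Each total has absolute value at most $\Lambda K$. Throughout the sweeps $H-p\le h\le H$, and $h=H$ at the end. A token that starts in block $i$ performs sweep $s$ in block $i+s-1$ and ends in block $i+6$.

Two fixed states take care of the ends of the tape. They vanish except as described.

- In $A$, blocks $1,\dots,w+5$ are regular with label $\alpha$. For $1\le j\le5$, block $K+j$ holds the rails and the marks that sweeps $1,\dots,j$ would leave there with lag $4\omega$.
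- In $A'$, for $1\le j\le6$, block $j$ holds the rails and the marks that sweeps $1,\dots,j$ would leave there with lag $4\alpha$. Blocks $K-w+2,\dots,K+6$ are regular with label $\omega$, except that the last one has no rails.

Let $I$ be the union of blocks $w+6,\dots,K$, and put $W=(w-1)p$, $m=w^2(H+\rho)$ and $\gamma_0=H$. The program adds $A$, performs the six sweeps, and removes $A'$.

To add $A$, we apply Lemma 8(1) to the $w+5$ periods that end at its tokens, and correct the result by $O(p)$ single-site pours. To remove $A'$, we make $O(p)$ single-site pours and then apply Lemma 8(2) to the $w+5$ periods that begin at its tokens. The intervals used in the two applications avoid $I$ and $I-W$, respectively.

Consequently, a closed run with initial state $g_0$ exists exactly when $g_0\le H$ is supported in $I$, has mass $m$, and the sweeps can take
$$g_0+A\qquad\text{to}\qquad g_0(\,\cdot+W)+A'.\tag{1}$$
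The program has $O(p)=O(1)$ steps, and its numbers have $O(\log w)$ bits.

### 3.5 Verification of the program

**Lemma 9.** *If a sequence $\sigma$ as in Lemma 7 exists, then there is a closed run.*

*Proof.* In $g_0$, make each block $c$ of $I$ regular with label $\sigma_c$. The token that performs sweep $s$ in block $c$ uses the lag $\lambda_s(c)$, where
$$\lambda_1(c)=\lambda_5(c)=4\sigma_c,\qquad\lambda_2(c)=\lambda_6(c)=4\sigma_{c+w},$$
$\lambda_3(c)$ is a probe for $\sigma_{c+w}$, and $\lambda_4(c)=\lambda_3(c-1)$.

We check the totals of the guesses. For $0\le d\le w+5$, the sum $\sum_{i=1}^K(4\sigma_{i+d}-4\sigma_i)$ telescopes to $d\Delta_0$. The codes used by token $i$ in sweeps 1, 2, 5 and 6 correspond to $d=0$, $w+1$, $4$ and $w+5$. So all four totals are right, provided the total in sweep 3 is $T$.

This prescribes the sum of the terms $\varphi$ in the probes, and the prescribed value is a multiple of $4$ between $0$ and $6Q^2K$. We reach it with at most $3K/4$ terms equal to $8Q^2$ and fewer than $4Q^2\le K/4$ terms equal to $2$.

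Guesses take place in zone 0, which has no marks. All lags used in advances are even, so marks lie on odd sites and tokens lie on even sites between advances. No site gets two marks. The tests succeed by the definition of $F(R)$, and each erasure removes a set written with the same lag. The marks in $A$ stand in for the sweeps missed by the last blocks, and those in $A'$ are the ones left in the first blocks. Finally, the token that ends in block $c$ has lag $4\sigma_{c+w-1}$. This gives (1). ∎

**Lemma 10.** *If there is a closed run, then a sequence $\sigma$ as in Lemma 7 exists.*

*Proof.* We first show that the run can be described by tokens. The total mass during the sweeps is at most $KH+(K+5)p$. The first move therefore selects all sites of mass at least $H$, and there are exactly $K$ of them. Call a mass $H$ on each of these a token.

As long as there are $K$ tokens of mass $h$, the remaining mass totals at most $(2K+5)p<H-p$. This is less than every amount, so only sites with tokens can be selected. By induction, every advance moves all the tokens and has the effect listed in the table, and the remaining mass is nonnegative at every site.

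Suppose that blocks $1,\dots,j$ are regular at the start of the sweeps, with labels $\sigma_1,\dots,\sigma_j$. This holds for $j=w+5$. Only the tokens that start in these blocks ever visit them. Their lags stay in $[-5\Lambda,5\Lambda]$, so every write, erase and test takes place in the intended zone. An odd lag is impossible in a sweep of one of these blocks: the token would stand on a rail mark between two advances, when the cap is $h$.

Consider a block $c$ with $5\le c\le j$, and let $\lambda_s(c)$ be the lag in its sweep $s$. The tests have the following consequences.

- By zone 1, $\lambda_2(c)$ is the code of some label $\sigma'_c$.
- By zone 2, $\lambda_3(c)$ is a probe.
- By zone 4, it is a probe for $\sigma'_c$.
- By zone 3, $(\sigma_c,\sigma'_c)\in R_v$.
- If $c\ge6$, then $\lambda_4(c)=\lambda_3(c-1)$, and zone 5 gives $(\sigma'_{c-1},\sigma'_c)\in R_h$.

A nonempty finite set contains no translate of itself other than itself. For $c\ge6$, the erasures thus force $\lambda_5(c)=\lambda_1(c)$ and $\lambda_6(c)=\lambda_2(c)$. In block 5, the marks prescribed by $A'$ force $\sigma'_5=\alpha$.

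It follows that after the sweeps, each block $c$ with $7\le c\le j$ is regular with label $\sigma'_{c-1}$. If $j<K$, apply this to $c=j+2-w$. By (1), block $j+1$ was regular at the start, with label $\sigma_{j+1}=\sigma'_{j+1-w}$. By induction, we may take $j=K$.

Put $\sigma_i=\alpha$ for $i\le0$ and $\sigma_i=\omega$ for $i>K$. The positions of the tokens in $A'$ show that $\sigma'_c=\omega$ for $K-w<c\le K$. Hence $\sigma'_c=\sigma_{c+w}$ for all $5\le c\le K$. We have thus verified all constraints of Lemma 7, apart from pairs equal to $(\alpha,\alpha)$ or $(\omega,\omega)$, which are allowed. ∎

Lemmas 7, 9 and 10 prove Theorem 6.

## 4 Packing in simple polygons

### 4.1 Preparing the instance

Consider an instance of Conveyor with $I=\{a,\dots,a+n\}$. An *idle* step is a pour of zero with the same cap on both sides. Insert two idle steps at the start, at the end, and between any two steps, and let $L$ be the new number of steps.

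Translate the tape and choose $N$ so that $I$, $I-W$ and all poured intervals lie in $[L,N-2]$, and so that all counts are at most $N$. Put $b=a-W-L$, so that $0\le b<a$.

Let $\delta_\ell,\kappa_\ell$ be the amount and count of step $\ell$, both zero for a pour. Let $F_\ell(x)$ be the mass poured in step $\ell$ on the sites less than $x$. In a run with selected sets $S_\ell$, the prefix sums $Z_\ell(x)=\sum_{y<x}g_\ell(y)$ satisfy
$$Z_\ell(x)=Z_{\ell-1}(x)+F_\ell(x)-\delta_\ell\mathbf 1_{S_\ell}(x-1).\tag{2}$$
If a closed run exists, the total poured mass is zero. Summing (2) and using $Z_L(x)=Z_0(x+W)$ then gives
$$\sum_x\sum_\ell F_\ell(x)-\sum_\ell\delta_\ell\kappa_\ell=Wm.\tag{3}$$
Both conditions can be checked in polynomial time. We assume that they hold, and otherwise output a fixed no-instance.

We use the following notation:
$$\phi_\ell(t)=F_\ell(t+\ell-1),\qquad\Phi=\sum_\ell\max_x|F_\ell(x)|,\qquad G=m+(N+1)\Phi,\qquad\Gamma=2G+1,$$
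$$M=N+n+1,\qquad X=5M,\qquad\Theta=10M(\Gamma+\max_\ell\gamma_\ell).$$
Note that $\phi_\ell(t)=0$ for $t\le0$.

### 4.2 Schematics of the construction

The frame has one *corridor* for each step. A corridor consists of $M$ *lanes* $t=-n,\dots,N$, and lane $t$ of corridor $\ell$ is a contiguous set of cells in row $t-\ell M$. The lanes $t\ge0$ carry the tape through the program. The lanes $t<0$ carry the final state back to the start.

```
    +-----------------+
  +-+                  \
 /                      \
|       corridor 1       \
 \                        +
  +---------------+       +-----------------+
                  +                         +-+
                   \                           \
                    \       corridor 2          |
                     \                         /
                      +-----------------------+
```
*Figure 1: The frame for two corridors, not to scale. From left to right, it has a fold, a bend and a fold.*

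For $1\le\ell<L$, lane $t$ of corridor $\ell$ ends in column $\ell X-t$, and lane $t$ of corridor $\ell+1$ begins in the same column. These $M$ columns form *bend* $\ell$. The two remaining ends are as follows, where $1\le r\le n$.

| Lanes of corridor 1 | First column | Lanes of corridor $L$ | Last column |
|---|---|---|---|
| $-r$ and $a+r$ | $r-n$ | $-r$ and $b+r$ | $LX+n-r$ |
| $0,\dots,a$ | $1-n$ | $0,\dots,b$ | $LX+n-1$ |
| $a+n+1,\dots,N$ | $1$ | $b+n+1,\dots,N$ | $LX-1$ |

The columns $r-n$ form the *left fold*, and the columns $LX+n-r$ form the *right fold*. The columns of a corridor that belong to no bend or fold form its *middle*.

The top cells of the columns of a bend or fold form a diagonal staircase, and so do the bottom cells. We fill the notches between consecutive cells of each staircase with triangles. The result is a frame $P_0$ with $O(L)$ vertices, in which each bend and fold has two mirrors.

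### 4.3 Components and gadgets

We state the contacts in shifted variables $\bar u,\bar v$. In lane $t$ of corridor $\ell$, put
$$u=\bar u-\ell\Theta+\Gamma\min(t,0).$$
Let $C_\ell(t)=\gamma_\ell t$ for $t\ge0$ and $C_\ell(t)=\Gamma t$ for $t<0$, and put
$$v=\begin{cases}\bar v-\Gamma r&\text{in column }r-n\text{ of the left fold},\\ \bar v-(2\ell-1)\Theta&\text{in the middle of corridor }\ell,\\ -\bar v-2\ell\Theta+C_\ell(t)&\text{in column }\ell X-t\text{ of bend }\ell,\\ -\bar v-2L\Theta+\Gamma r&\text{in column }LX+n-r\text{ of the right fold}.\end{cases}$$

**Bends.** For $1\le\ell<L$ and all $t$, require $\bar u\le\bar v$ at the last cell of lane $t$ in corridor $\ell$. Require $\bar u\ge\bar v+\phi_{\ell+1}(t)$ at the first cell of lane $t$ in corridor $\ell+1$.

**Folds.** In corridor 1, require $\bar u\ge\bar v$ at the first cell of lane $a+r$, and $\bar u\ge-\bar v$ at the first cell of lane $-r$. In corridor $L$, require $\bar u\le\bar v$ at the last cell of lane $b+r$, and $\bar u\le-\bar v$ at the last cell of lane $-r$.

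**End walls.** At the first cell of lane $t$ in corridor 1, require $\bar u\ge0$ if $0\le t\le a$, and $\bar u\ge m$ if $t>a+n$. These contacts are at the upper left corners. At the last cell of lane $t$ in corridor $L$, require $\bar u\le0$ if $0\le t\le b$, and $\bar u\le m$ if $t>b+n$. These contacts are at the lower right corners.

**Counters.** Let $i_\ell=(\ell-1)X+2M$ and $i'_\ell=i_\ell+\kappa_\ell+n+1$. Both columns lie well inside the middle of corridor $\ell$. Require $\bar v\le0$ at the top cell of column $i_\ell$, by a contact at its upper left corner. Require $\bar v\ge1$ at the bottom cell of column $i'_\ell$, by a contact at its lower right corner.

In the variables $u,v$, each requirement has the form (D4) for the edge on which the cell rests. A contact on a wall also constrains the neighboring cell that rests on the wall at the same point. The contacts form $O(L)$ stretches, no reflex vertex is a contact of both its edges, and all values $|\beta|$ are at most $B=4(L+1)\Theta$.

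### 4.4 From a run to a packing

**Lemma 11.** *If there is a closed run, then the displacement system has a solution bounded by $B$.*

*Proof.* Put $z^\ell_t=Z_\ell(t+\ell)$ for $t\ge0$, and $z^\ell_{-r}=-Z_0(a+r)$.

In corridor $\ell$, let *interface* $t$ be the boundary between lanes $t$ and $t+1$. Call it *open* if $t<0$ or $t+\ell-1\in S_\ell$. At time $\ell-1$, all mass lies in $[L,N+\ell-2]$, so exactly $n+\kappa_\ell$ interfaces are open. Define $f(-n)=i'_\ell$, and let $f(t+1)=f(t)-1$ if interface $t$ is open and $f(t+1)=f(t)$ otherwise. Then $f(N)=i_\ell+1$.

A cell in column $i$ of lane $t$ is *early* if $i<f(t)$, and *late* otherwise. We assign the values as follows.

- Early cells have $\bar u=z^{\ell-1}_t+\phi_\ell(t)$, and late cells have $\bar u=z^\ell_t$.
- In the middle, early cells have $\bar v=0$ and late cells have $\bar v=1$.
- Column $\ell X-t$ of bend $\ell$ has $\bar v=z^\ell_t$.
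- The column with parameter $r$ in either fold has $\bar v=Z_0(a+r)$.

Since the run is closed, $z^L_t=Z_0(t+a-b)$ for $t\ge0$. All contact constraints now follow by substitution. This includes those on neighboring cells, which are in lane $a+1$ at the left wall, in lane $-1$ at the right wall, and in columns $i_\ell-1$ and $i'_\ell+1$. The solution is bounded by $B$.

By (2), the late value in a lane is at least the early value. Indeed, for $t\ge0$ the difference is the mass that step $\ell$ leaves in place at site $t+\ell-1$, and for $t<0$ it is zero. Also, $v$ is nondecreasing upwards in each column. This proves (D1).

Both the early and the late values of $u$ are nondecreasing in $t$, because masses are nonnegative. The term $\ell\Theta$ makes $u$ larger in higher corridors. Hence the first alternative of (D2) always holds.

For (D3), note that $v$ is constant on each column of a bend or fold, and nonincreasing from left to right within each bend or fold. This uses $g_\ell\le\gamma_\ell$ and $m\le\Gamma$. The multiples of $\Theta$ make $v$ decrease from each fold, middle or bend to the next. So the second alternative of (D3) can fail only in a middle, with the upper left cell early and the lower right cell late.

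In that case the interface $t$ between the two cells is not open. Then (2) gives $z^\ell_t=z^{\ell-1}_{t+1}+\phi_\ell(t+1)$, which is the first alternative. ∎

### 4.5 Verifying the construction

Fix any solution of the displacement system. Let $\mathrm{in}^\ell_t$ and $\mathrm{out}^\ell_t$ be the values of $\bar u$ at the first and last cell of lane $t$ in corridor $\ell$. Put $z^0_t=\mathrm{in}^1_t$ and $z^L_t=\mathrm{out}^L_t$. For $1\le\ell<L$, let $z^\ell_t$ be the value of $\bar v$ at the last cell of lane $t$ in corridor $\ell$.

By (D1), $\bar v$ is nondecreasing downwards in the bends and the right fold, and upwards in the left fold. The contacts at the bends and folds therefore give
$$z^{\ell-1}_t+\phi_\ell(t)\le\mathrm{in}^\ell_t\le\mathrm{out}^\ell_t\le z^\ell_t,\tag{4}$$
$$z^L_{b+r}\le-z^L_{-r}\le-z^0_{-r}\le z^0_{a+r}.\tag{5}$$

**Lemma 12.** *All values $\mathrm{in}^\ell_t$ and $\mathrm{out}^\ell_t$ lie in $[-G,G]$.*

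*Proof.* By (4), the values in lane $t$ lie between $z^0_t-\Phi$ and $z^L_t+\Phi$, and $z^0_t\le z^L_t+\Phi$. Use (5), the end walls and $b<a$. Upward induction on $t\ge0$ gives $z^0_t\ge-t\Phi$, and downward induction gives $z^L_t\le m+(N-t)\Phi$. This bounds the lanes $t\ge0$. The values in lane $-r$ lie between $-z^0_{a+r}$ and $-z^L_{b+r}$. ∎

The next lemma shows how the slopes of the mirrors encode the caps.

**Lemma 13.** *For $1\le\ell<L$ and $0\le t<N$, we have $z^\ell_t\ge\mathrm{out}^\ell_{t+1}-\gamma_\ell$. If $\phi_{\ell+1}=0$, we also have $\mathrm{in}^{\ell+1}_t\ge z^\ell_{t+1}-\gamma_\ell$.*

*Proof.* Apply (D3) to the last cells of lanes $t+1$ and $t$ in corridor $\ell$. It says that $\mathrm{out}^\ell_{t+1}\le\mathrm{out}^\ell_t$ or $z^\ell_{t+1}-\gamma_\ell\le z^\ell_t$. By (4), either alternative implies the first claim.

Let $y_t$ be the value of $\bar v$ at the first cell of lane $t$ in corridor $\ell+1$. Then $z^\ell_t\le y_t\le\mathrm{in}^{\ell+1}_t$. For these cells, (D3) says that $\mathrm{in}^{\ell+1}_{t+1}\le\mathrm{in}^{\ell+1}_t$ or $y_{t+1}-\gamma_\ell\le y_t$. Either alternative implies the second claim. ∎

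**Lemma 14.** *For each $\ell$, there is a set $O_\ell\subseteq\{0,\dots,N-1\}$ of size at most $\kappa_\ell$ such that $\mathrm{out}^\ell_t\ge\mathrm{in}^\ell_{t+1}$ for all other $t\in\{0,\dots,N-1\}$.*

*Proof.* In corridor $\ell$, we have $\bar v\le0$ throughout column $i_\ell$ and $\bar v\ge1$ throughout column $i'_\ell$. Let $f(t)$ be the first column after $i_\ell$ in which lane $t$ has $\bar v>0$. By (D1), $f$ is nonincreasing. Its values lie in $(i_\ell,i'_\ell]$, so it decreases at no more than $\kappa_\ell+n$ interfaces.

Suppose $f(t)=f(t+1)=i$. The cell in column $i$ of lane $t$ has a larger value of $v$ than the cell in column $i-1$ of lane $t+1$. By (D3), its value of $u$ is at least as large.

For $t\ge0$, this gives $\mathrm{out}^\ell_t\ge\mathrm{in}^\ell_{t+1}$. For $t<0$, it gives $\mathrm{out}^\ell_t\ge\mathrm{in}^\ell_{t+1}+\Gamma$, contrary to Lemma 12. So $f$ decreases at all $n$ negative interfaces, and hence at no more than $\kappa_\ell$ others. ∎

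**Lemma 15.** *If the displacement system has a solution, then there is a closed run.*

*Proof.* Let $m_\ell$ be $m$ plus the mass poured in the first $\ell$ steps, so that $m_L=m$. Lanes $0$ and $N$ meet end walls at both ends. By (4), this forces $z^\ell_0=0$ and $z^\ell_N=m_\ell$ for all $\ell$.

Define $Z_\ell(t+\ell)=z^\ell_t$ for $0\le t\le N$, and extend $Z_\ell$ by $0$ to the left and by $m_\ell$ to the right. Let $S_\ell=O_\ell+\ell-1$. We claim that for all $x$,
$$Z_\ell(x)\ge Z_{\ell-1}(x)+F_\ell(x)-\delta_\ell\mathbf 1_{S_\ell}(x-1),\tag{6}$$
$$Z_0(x)\ge Z_L(x-W).\tag{7}$$

For (6), write $x=t+\ell$. If $t\notin[0,N-1]$, the two sides are equal. If $t\in[0,N-1]\setminus O_\ell$, use Lemma 14 and (4). If $t\in O_\ell$, then step $\ell$ is a move, so $1<\ell<L$ and $\phi_\ell=0$. Lemma 13 and (4) then give
$$z^\ell_t\ge z^{\ell-1}_{t+1}-\min(\gamma_{\ell-1},\gamma_\ell)\ge z^{\ell-1}_{t+1}-\delta_\ell.$$

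Inequality (7) follows from (5) when $a<x\le a+n$. The end walls give $Z_0(x)\ge0\ge Z_L(x-W)$ for $x\le a$, and $Z_0(x)\ge m\ge Z_L(x-W)$ for $x>a+n$.

Now sum over $x$, using (7), (6) and (3) in turn:
$$Wm=\sum_x\big(Z_L(x)-Z_L(x-W)\big)\ge\sum_x\big(Z_L(x)-Z_0(x)\big)\ge\sum_x\sum_\ell F_\ell(x)-\sum_\ell\delta_\ell|S_\ell|\ge Wm.$$
Thus (6) and (7) are equations, and $|S_\ell|=\kappa_\ell$ for every $\ell$.

Put $g_\ell(x)=Z_\ell(x+1)-Z_\ell(x)$. By equality in (7), $g_0$ is supported in $I$, has total mass $m$, and satisfies $g_L(x)=g_0(x+W)$. By equality in (6), each step changes the masses as prescribed.

Next, (4) gives $Z_\ell(x+1)\ge Z_{\ell-1}(x)+F_\ell(x)$. Together with equality in (6), this says that $g_\ell\ge0$ after a pour, and that $g_{\ell-1}\ge\delta_\ell\mathbf 1_{S_\ell}$ before a move. So all steps are legal. The functions $g_1,\dots,g_L$ are nonnegative, and hence so is $g_0$.

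It remains to check the caps. Let $\ell>1$ be an idle step, so that $O_\ell$ is empty. For $0\le t\le N-2$, equality in (6) and Lemmas 14 and 13 give
$$z^{\ell-1}_{t+1}=z^\ell_t\ge\mathrm{in}^\ell_{t+1}\ge z^{\ell-1}_{t+2}-\gamma_{\ell-1}.$$
Also $z^{\ell-1}_1=z^\ell_0=0$. Hence $g_{\ell-1}\le\gamma_{\ell-1}$. Since idle steps were inserted in pairs, every state and its cap occur just before such a step. ∎

### 4.6 Proof of Theorem 1

Take an instance of Conveyor with constantly many steps, as provided by Theorem 6. Construct the frame and contacts above, and apply Lemma 5. In polynomial time this gives a simple polygon $P$ with $O(L)=O(1)$ vertices. The number $k=|D|$ is a sum of $O(L)$ arithmetic progressions, so it is also computable in polynomial time. By Lemmas 5, 11 and 15, $k$ unit squares can be packed into $P$ if and only if there is a closed run. This proves hardness.

For membership, let $P$ be any polygon, possibly with holes. Triangulate the part of its bounding box that lies outside $P$. Two convex polygons have disjoint interiors exactly when the line through an edge of one of them separates them. Guess such an edge for every pair of squares, and for every pair of a square and a triangle. Together with containment in the box, these choices give linear inequalities in the $2k$ coordinates. Feasibility can be decided in time polynomial in $k$ and the input size, so the problem is in NEXP. ∎

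## 5 Concluding remarks

Theorem 1 determines the complexity of packing axis-aligned unit squares into a polygon in the standard binary representation. Together with [4, 9], it separates the general problem from its restriction to grid polygons, which is NP-complete. In particular, no polynomial-size certificates for packings exist in general, however the packings are encoded.

Our polygon is far from convex, and the counters depend on bumps in opposite walls. We do not know whether the problem is NEXP-hard for convex polygons. It would also be interesting to find the smallest number of vertices for which it is NEXP-hard. Our constant depends on the tile set of [11] and is very large.

The covering and partitioning problems of [4] are natural next targets. For covers, diagonal edges impose different constraints on the displacements, so Lemmas 4 and 13 would need replacements. For disks, or for squares that may rotate, the first obstacle is to find an analogue of Lemma 4 for containers with exponentially long edges.

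## References

[1] A. Aamand, M. Abrahamsen, T. D. Ahle and P. M. R. Rasmussen. Tiling with squares and packing dominos in polynomial time. *ACM Trans. Algorithms* 19(3), 2023.

[2] M. Abrahamsen, K. Buchin, M. Buchin, L. Kleist, M. Löffler, L. Schlipf, A. Schulz and J. Stade. Reconfiguration of unit squares and disks: PSPACE-hardness in simple settings. *SoCG*, 2025.

[3] M. Abrahamsen, T. Miltzow and N. Seiferth. Framework for $\exists\mathbb R$-completeness of two-dimensional packing problems. *TheoretiCS* 3, 2024.

[4] M. Abrahamsen and J. Stade. Hardness of packing, covering and partitioning simple polygons with unit squares. *SIAM J. Comput.* 55, 2026. Preliminary version at FOCS 2024; arXiv:2404.09835.

[5] C. Baur and S. P. Fekete. Approximation of geometric dispersion problems. *Algorithmica* 30(3), 2001.

[6] F. Berman, D. S. Johnson, F. T. Leighton, P. W. Shor and L. Snyder. Generalized planar matching. *J. Algorithms* 11(2), 1990.

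[7] Q. Chen and B. Xie. Counting square tilings with a fixed set of polyominoes is #EXP-complete. arXiv:2610.42063, 2026.

[8] E. D. Demaine, J. S. B. Mitchell and J. O'Rourke, editors. *The Open Problems Project*, Problem 56: Packing unit squares in a simple polygon.

[9] D. El-Khechen, M. Dulieu, J. Iacono and N. van Omme. Packing $2\times2$ unit squares into grid polygons is NP-complete. *CCCG*, 2009.

[10] R. J. Fowler, M. Paterson and S. L. Tanimoto. Optimal packing and covering in the plane are NP-complete. *Inf. Process. Lett.* 12(3), 1981.

[11] D. Gottesman and S. Irani. The quantum and classical complexity of translationally invariant tiling and Hamiltonian problems. *Theory of Computing* 9, 2013. arXiv:0905.2419.

[12] D. S. Hochbaum and W. Maass. Approximation schemes for covering and packing problems in image processing and VLSI. *J. ACM* 32(1), 1985.

[13] D. S. Hochbaum, N. Megiddo, J. Naor and A. Tamir. Tight bounds and 2-approximation algorithms for integer programs with two variables per inequality. *Math. Programming* 62, 1993.

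[14] M. V. Marathe, H. B. Hunt III, R. E. Stearns and V. Radhakrishnan. Approximation algorithms for PSPACE-hard hierarchically and periodically specified problems. *SIAM J. Comput.* 27(5), 1998.

[15] N. Oler. An inequality in the geometry of numbers. *Acta Math.* 105, 1961.

[16] J. I. Seiferas, M. J. Fischer and A. R. Meyer. Separating nondeterministic time complexity classes. *J. ACM* 25(1), 1978.
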